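\documentclass[11pt]{amsart}
\usepackage{mathrsfs,amsfonts,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\numberwithin{equation}{section}

\def\A{{\mathscr{A}}}
\def\B{{\mathscr{B}}}
\def\C{{\mathbb{C}}}
\def\CC{{\mathscr{C}}}
\def\E{{\mathscr{E}}}
\def\k{{\Bbbk}}
\def\M{{\mathscr{M}}}
\def\V{{\mathscr{V}}}
\def\LL{{\mathscr{L}}}
\def\QQ{{\overline{Q}}}
\def\Z{{\mathbb{Z}}}
\newcommand{\hh}{{\mathsf{H}}}
\newcommand{\jj}{{\underline{j}}}
\newcommand{\kk}{{\underline{k}}}
\newcommand{\la}{{\lambda}}
\newcommand{\p}{{\mathfrak{p}}}
\newcommand{\ia}{{\mathfrak{a}}}
\newcommand{\RR}{{\mathsf{R}}}
\newcommand{\DD}{{\mathsf{D}}}
\newcommand{\ot}{\otimes}
\newcommand{\lot}{\otimes^{\mathbf L}}
\newcommand{\Hom}{\operatorname{Hom}}
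\newcommand{\RHom}{\mathbf{R}\!\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ag}{\operatorname{a}}

\begin{document}

\title[Derived reflection functors]{Derived reflection functors and the classification of symplectic reflection algebras for wreath products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a connected non-Dynkin quiver, we prove that Gan's reflection functors induce perverse derived equivalences for all parameters, over any commutative ring. They satisfy the braid relations, and their derived functors are the ones Gan conjectured. We then classify the symplectic reflection algebras of a wreath product group with $t\neq0$ up to derived equivalence, and the simple ones up to Morita equivalence.
\end{abstract}

\maketitle

\section{\bf Introduction}

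The algebras $\A_{n,\la,\nu}$ of Gan and Ginzburg \cite{GG} deform the wreath product of $S_n$ with the preprojective algebra of a quiver $Q$. Extending the case $n=1$ of Crawley-Boevey and Holland \cite{CBH}, Gan attached to each vertex $i$ without edge-loop a reflection functor $F_i$ from $\A_{n,\la,\nu}$-modules to $\A_{n,r_i\la,\nu}$-modules. His main theorem \cite[Theorem 5.1]{Ga} says that $F_i$ is an equivalence for generic parameters; over $\C$, this means $\la_i+p\nu\neq0$ for all integers $|p|<n$. Our aim is to treat all parameters, and then to prove a converse in affine type.

Let $Q$ be connected and not Dynkin. We prove in Theorem \ref{main} that $\mathbf RF_i$ is an equivalence of derived categories for \emph{every} $(\la,\nu)$, over every commutative ring. The same theorem proves the conjecture of \cite[\S5.3]{Ga} that a certain explicit complex computes $\mathbf RF_i$. For each Dynkin quiver, this conjecture is false. Theorem \ref{perverse} shows that the equivalence is perverse and finds the exact cohomological dimension of $F_i$. In particular, Gan's genericity condition is necessary as well as sufficient. Theorem \ref{braid} gives the braid relations for all parameters.

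For generic parameters, the Weyl group relations are due to Etingof, Gan, Ginzburg and Oblomkov \cite{EGGO}. For $n=1$, all parameters were treated by Crawley-Boevey and Kimura \cite{CBK}, building on the tilting ideals of \cite{IR,BIRS}. We obtain our equivalences by deforming tensor powers of these ideals.

When $Q$ is the McKay quiver of a nontrivial finite group $\Gamma\subset SL_2(\C)$, the algebra $\A_{n,\la,\nu}$ is Morita equivalent to a symplectic reflection algebra \cite{EG} of $S_n\ltimes\Gamma^n$. Gan's paper was motivated by the problem of classifying these algebras. Let $n\geq2$, let $\delta$ be the minimal positive imaginary root, and suppose $\la\cdot\delta=\la'\cdot\delta=1$; up to scaling, this is the case $t\neq0$. We prove in Theorem \ref{class} that $\A_{n,\la,\nu}$ and $\A_{n,\la',\nu'}$ are derived equivalent if and only if
$$\la'\in\widetilde W\la\qquad\mbox{and}\qquad \nu'\in\pm\nu+\Z,$$
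where $\widetilde W$ is generated by the reflections and the graph automorphisms. The only exception is the Weyl group $B_2$, which has one more symmetry. For simple algebras, this is also the Morita classification. Theorem \ref{typeA} is the corresponding result for $\Gamma=\{1\}$.

The derived equivalences which shift the parameters by integers are due to Gordon and Losev \cite{GL,L2}. Perverse wall-crossing functors for these algebras also appear in \cite{L2}. In the converse direction, Hodges \cite{Ho} solved the Morita problem for the primitive quotients of $U(\mathfrak{sl}_2)$, and Berest, Etingof and Ginzburg \cite{BEG} solved it for $\Gamma=\{1\}$ and transcendental parameter. Tikaradze \cite{Ti} settled the case $n=1$, and some rational parameters for $\Gamma=\{1\}$. We know of no earlier classification when $n\geq2$ and $\Gamma\neq\{1\}$.

From \cite{Ho,BEG} we take the idea of evaluating traces on $K_0$. Our additions are to use the class of the diagonal bimodule, and to deform a given equivalence over a formal neighborhood of the parameter. The latter step makes every parameter behave like a generic one.

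Two cases are left open. We do not classify the algebras with $t=0$. For nonsimple algebras with $t\neq0$, our condition is necessary for Morita equivalence, but we do not determine when it is sufficient.

Section 2 constructs the bimodule representing $F_i$ and states four lemmas, which are proved in Section 3. Section 4 contains the results on reflection functors. Section 5 deduces the classification from Proposition \ref{rigid}, whose proof occupies Section 6.

\section{\bf Construction of the tilting bimodules}

\subsection{}
Let $\k$ be a nonzero commutative ring, and $Q$ a finite quiver with vertex set $I$; edge-loops are allowed. Its double $\QQ$ has an extra edge $a^*$ opposite to each $a\in Q$. Put $B=\bigoplus_{j\in I}\k e_j$, and let $E$ be the $B$-bimodule spanned by the edges of $\QQ$, with $a=e_{h(a)}ae_{t(a)}$. Fix $n\geq1$, and put
$$\B=B^{\ot n},\qquad \E=\bigoplus_{\ell=1}^nB^{\ot(\ell-1)}\ot E\ot B^{\ot(n-\ell)}.$$
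We write $a_\ell$ and $e_{j,\ell}$ for $a$ and $e_j$ placed in the $\ell$-th factor, and $e_\jj=e_{j_1}\ot\cdots\ot e_{j_n}$ for $\jj\in I^n$. Let $s_{\ell m}\in S_n$ be the transposition, and $\sigma_{\ell m}=s_{\ell m}\sum_je_{j,\ell}e_{j,m}$.

For $\la\in B$ and $\nu\in\k$, the algebra $\A_{n,\la,\nu}$ is the quotient of $T_\B\E\rtimes S_n$ by
\begin{gather}
\rho_\ell:=\sum_{a\in Q}[a_\ell,a^*_\ell]-\sum_{j\in I}\la_je_{j,\ell}-\nu\sum_{m\neq\ell}\sigma_{\ell m}=0,\label{rel1}\\
[a_\ell,b_m]=\nu\,\epsilon(a,b)\,s_{\ell m}e_{t(a),\ell}\,e_{t(b),m}\qquad(a,b\in\QQ,\ \ell\neq m).\label{rel2}
\end{gather}
Here $\epsilon(a^*,a)=1=-\epsilon(a,a^*)$ for $a\in Q$, and $\epsilon$ vanishes on all other pairs.

Let $(\ ,\ )$ be the symmetrized Ringel form on $\Z^I$, and $\epsilon_j$ the coordinate vectors. For a vertex $i$ without edge-loop, put $(r_i\la)_j=\la_j-(\epsilon_i,\epsilon_j)\la_i$. These reflections give an action on $B$ of the Weyl group $W$, with Coxeter generators $s_i$.

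\subsection{} \label{recall}
We recall the functor $F_i$ from \cite[\S2 and \S5.3]{Ga}. Fix a vertex $i$ without edge-loop, and write $\A=\A_{n,\la,\nu}$, $\A'=\A_{n,r_i\la,\nu}$. Reversing an edge, by $a\mapsto a^*$ and $a^*\mapsto-a$, does not change these algebras. We use this to make $i$ a sink in both. Let $Q_i$ be the set of edges of $Q$ with head $i$.

For $\jj\in I^n$, put $\Delta(\jj)=\{p\mid j_p=i\}$. Given $D\subset\Delta(\jj)$ and $\xi:D\to Q_i$, let $t(\jj,\xi)$ be obtained from $\jj$ by replacing $j_p$ with $t(\xi(p))$ for all $p\in D$. For a left $\A$-module $V$, put
$$V_\jj=e_\jj V,\qquad V(\jj,D)=\bigoplus_{\xi:D\to Q_i}V_{t(\jj,\xi)}.$$
For $p\in D$, the edges $\xi(p)_p$ define a map $\pi_p:V(\jj,D)\to V(\jj,D\setminus\{p\})$, and the edges $\xi(p)^*_p$ define a map $\mu_p$ in the opposite direction. The group $S_n$ acts on the sum of all the $V(\jj,D)$, and permutes these maps according to their indices. By \cite[Lemma 2.2]{Ga}, for $p\neq q$ we have
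\begin{equation}\label{pimu}
\begin{gathered}
\pi_p\pi_q=\pi_q\pi_p,\qquad \mu_p\mu_q=\mu_q\mu_p,\qquad \pi_p\mu_q=\mu_q\pi_p-\nu s_{pq},\\
\pi_p\mu_p=\la_i+\nu\sum_{m\in\Delta(\jj)\setminus D}s_{pm}\quad\mbox{on }V(\jj,D\setminus\{p\}).
\end{gathered}
\end{equation}
Gan's complex $\CC^\bullet(V)=\bigoplus_\jj\CC^\bullet(V)_\jj$ of $\B\rtimes S_n$-modules is
$$\CC^r(V)_\jj=\bigoplus_{|\Delta(\jj)\setminus D|=r}V(\jj,D)\ot\det(\Delta(\jj)\setminus D),\qquad d=\sum_p\pi_p\ot(-\wedge p),$$
where $\det(J)$ is the top exterior power of $\Z J$. Note that:
\begin{equation}\label{shape}
\parbox{0.85\textwidth}{$\CC^r(V)_\jj$ is a sum of spaces $V_\kk$ with $|\Delta(\kk)|=r$. It is $V_\jj$ if $r=|\Delta(\jj)|$, and zero if $r>|\Delta(\jj)|$.}
\end{equation}

By definition, $F_i(V)=H^0(\CC^\bullet(V))$. By \cite[Proposition 2.7]{Ga}, the following rules make it an $\A'$-module. Edges not touching $i$ act componentwise. For $a\in Q_i$, the element $a^*_\ell$ acts by projection to the summands with $\xi(\ell)=a$. The element $a_\ell$ acts on $F_i(V)_\jj$ by the inclusion of those summands, followed by $-\la_i+\mu_\ell\pi_\ell+\nu\sum_{m\in\Delta(\jj)}s_{m\ell}$.

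\subsection{}
The functor $V\mapsto V(\jj,D)$ is represented by $P(\jj,D)=\bigoplus_\xi\A e_{t(\jj,\xi)}$. Hence
$$\CC^\bullet(V)=\Hom_\A(P_\bullet,V)$$
for a complex $P_n\to\cdots\to P_0$ of finitely generated projective left $\A$-modules, with a compatible right action of $\B\rtimes S_n$. Put $T_i=H_0(P_\bullet)$. Then $F_i=\Hom_\A(T_i,-)$, so by Yoneda's lemma $T_i$ is an $\A$-$\A'$-bimodule. Its formation commutes with change of the ring $\k$.

For $1\leq m\leq n$, we define
$$\mathsf C_m=\k[S_m]\big/\big\langle\la_i+\nu(s_{12}+\cdots+s_{1m})\big\rangle,$$
the quotient by a two-sided ideal. We put $\mathsf C_0=\k$.

\subsection{} \label{univ}
In this subsection, $Q$ is connected and not a finite Dynkin quiver. Its lemmas are proved in Section 3.

Everything above is obtained by base change from the polynomial ring $K=\Z[\la_j\ (j\in I),\nu]$. Over $K$ there is a grading, which we call \emph{weight}. Edges have weight $1$, the variables $\la_j,\nu$ have weight $2$, and the generators of $P(\jj,D)$ have weight $2|\Delta(\jj)|-|D|$. The rules in \ref{recall} show that $P_\bullet$ is a graded complex and $T_i$ a graded bimodule.

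Call a graded $K$-module \emph{good} if it has a homogeneous basis with finitely many elements of weight $\leq w$, for each $w$. Graded direct summands of good modules are good. A bar denotes reduction modulo all the $\la_j$ and $\nu$. For a field $\mathbb F$, a subscript $\mathbb F$ denotes the tensor product of this reduction with $\mathbb F$.

\begin{lemma}\label{nak}
Let $C$ be a complex of graded $K$-modules such that $\bigoplus_rC^r$ is good. Suppose that, for every field $\mathbb F$, the cohomology of $C_{\mathbb F}$ lies in degree $0$. Then $H^0(C)$ is good, and $C$ is homotopy equivalent to $H^0(C)$ over $K$.
\end{lemma}

Let $\Pi$ be the undeformed preprojective algebra over $\Z$, so that $\overline\A=\Pi^{\ot n}\rtimes S_n$. The next lemma is an integral form of the PBW theorem \cite[Theorem 2.2.1 and Remark 2.2.6]{GG}.

\begin{lemma}\label{pbw}
Over $K$, the algebra $\A$ is good. In particular, $\Pi$ is free over $\Z$.
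\end{lemma}

Define ideals $\ia_i=\Pi(1-e_i)\Pi$ of $\Pi$ and $J_i=\ia_i^{\ot n}\rtimes S_n$ of $\overline\A$.

\begin{lemma}\label{origin}
We have $\overline{T_i}\cong J_i$ as graded bimodules. Over any field, and with $\la=0$ and $\nu=0$, the following hold.

{\rm (i)} $P_\bullet$ is a resolution of $J_i$, and right multiplication gives an isomorphism $\A\to\RHom_\A(J_i,J_i)$.

{\rm (ii)} If $w=s_{i_1}\cdots s_{i_k}$ is reduced, multiplication identifies $J_{i_1}\lot\cdots\lot J_{i_k}$ with the ideal $J_{i_1}\cdots J_{i_k}$. This ideal depends only on $w$.
\end{lemma}

\begin{lemma}\label{top}
Let $0\leq m\leq n$ and $k\in I\setminus\{i\}$. Let $\jj=(i,\ldots,i,k,\ldots,k)$, where $i$ occurs $m$ times. Over any $\k$, the $\k$-module $\mathsf C_m$ is a direct summand of $H^m(\CC^\bullet(\A))_\jj$.
\end{lemma}

\section{\bf Proofs of the lemmas}

We use the theorem of Etingof and Eu \cite{EE} that, over any field, the Koszul complex
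\begin{equation}\label{koszul}
0\to\Pi\to\Pi\ot_BE\to\Pi_+\to0
\end{equation}
is exact. Here $\Pi_+$ is the part of positive weight.

\medskip
{\bf Proof of Lemma \ref{nak}}:
Each weight component of $\overline C$ is a finite complex of free abelian groups of finite rank. It is therefore a sum of complexes $\Z$ and $\Z\xrightarrow{N}\Z$ with $N\neq0$. By hypothesis, the former lie in degree $0$ and each $N$ is $\pm1$. For each summand of the second kind, lift the generator of its source to a homogeneous $x\in C$. The elements $x$ and $dx$, together with lifts of the remaining generators, form a basis of $C$ by the graded Nakayama lemma. The $x$ and $dx$ span a contractible subcomplex, which is termwise a direct summand. The quotient is a good module in degree $0$. \qed

\medskip
{\bf Proof of Lemma \ref{pbw}}:
Add to $\QQ$ a loop at each vertex, of weight $2$ and cohomological degree $-1$. Let $\eta$ be the sum of these loops. Define $\widetilde\A$ in the same way as $\A$, but omit (\ref{rel1}), and let the new loops supercommute with all edges in other factors.

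These relations are $S_n$-stable and consistent with exchanging the two arguments. The right side of (\ref{rel2}) commutes with every edge in a third factor. So all ambiguities resolve when we sort edges by factor and move permutations to the right. By the diamond lemma, $\widetilde\A$ has the $K$-basis $w_1\cdots w_n\sigma$, where $w_\ell$ is a path in the $\ell$-th factor and $\sigma\in S_n$.

For $b\in\QQ$ and $m\neq\ell$, relation (\ref{rel2}) gives
$$\Big[\sum_{a\in Q}[a_\ell,a_\ell^*],\,b_m\Big]=\nu\big[b_\ell,\,s_{\ell m}e_{h(b),\ell}e_{t(b),m}\big]=\nu[\sigma_{\ell m},b_m].$$
Thus $[\rho_\ell,b_m]=0$. We also have
$$[\rho_\ell,\eta_m]+[\rho_m,\eta_\ell]=-\nu[\sigma_{\ell m},\eta_\ell+\eta_m]=0.$$
Consequently $d\eta_\ell=\rho_\ell$ defines a $\B\rtimes S_n$-linear differential on $\widetilde\A$, killing the old edges, and $H^0(\widetilde\A)=\A$.

We have $\widetilde\A_{\mathbb F}=\widetilde\Pi^{\ot n}\rtimes S_n$, where $\widetilde\Pi$ is the case $n=1$ over $\mathbb F$. The complex $\widetilde\Pi_+=(\widetilde\Pi\ot_BE)\oplus\widetilde\Pi\eta$ is the cone of a map $\widetilde\Pi\to\widetilde\Pi\ot_BE$ lifting the first map of (\ref{koszul}). By induction on the weight, $\widetilde\Pi\to\Pi_{\mathbb F}$ is a quasi-isomorphism. Now apply the K\"unneth formula and Lemma \ref{nak}. \qed

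\medskip
Since $\Pi$ is free, (\ref{koszul}) is exact over $\Z$ too. The same holds for its analogue for right modules.

\medskip
{\bf Proof of Lemma \ref{origin}}:
First let $n=1$. For $j\neq i$, we have $\overline{P_\bullet}e_j=\Pi e_j=\ia_ie_j$. The complex $\overline{P_\bullet}e_i$ is $\Pi e_i\to\bigoplus_{a\in Q_i}\Pi e_{t(a)}$. Let $g_a$ be the generators of its last term. By (\ref{koszul}), the map $g_a\mapsto a^*$ makes it a resolution of $\Pi_+e_i=\ia_ie_i$. The right action of $a,b\in Q_i$ and their opposites is given by $e_{t(a)}\cdot a^*=g_a$ and $g_b\cdot a=b^*a$. This agrees with multiplication in $\ia_i$.

Over a field, the following facts are contained in \cite[Theorems 1.1, 1.5 and 1.7]{CBK}. Every product of ideals $\ia_j$ is a tilting module of projective dimension at most $1$, whose endomorphisms are the right multiplications. The product $\ia_w$ along a reduced word depends only on $w$, and $w\mapsto\ia_w$ is injective. This proves (i).

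For (ii), we recall the argument of \cite{BIRS}. Suppose $s_iw$ is longer than $w$. Let $0\to Y_1\to Y_0\to\ia_w\to0$ be a minimal graded projective resolution. Since $\operatorname{Ext}^1(\ia_w,\ia_w)=0$, every map $Y_1\to\ia_w$ extends to $Y_0$, and so lands in $\Pi_+\ia_w$. Since $\ia_i\ia_w\neq\ia_w$, we have $e_i\ia_w\not\subset\Pi_+\ia_w$. Hence no shift of $\Pi e_i$ is a summand of $Y_1$. So $\operatorname{Tor}_r(\Pi/\ia_i,\ia_w)=0$ for $r>0$, which gives $\ia_i\lot\ia_w=\ia_i\ia_w$.

Now let $n$ be arbitrary. When $\nu=0$, the rules in \ref{recall} act on each factor separately. Thus $\overline{P_\bullet}$ is induced from the $n$-th tensor power of the complex above, and $\overline{T_i}=J_i$. The remaining assertions follow from the case $n=1$ and the K\"unneth formula. \qed

\medskip
{\bf Proof of Lemma \ref{top}}:
Put $U_D=\A(\jj,D)$ for $D\subset[1,m]$, and $U=\bigoplus_DU_D$. The module in question is $U_\emptyset/\sum_p\pi_pU_{\{p\}}$. We construct a basis of $U$ over $K$.

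Put $\Pi_\oplus=\bigoplus_{a\in Q_i}e_{t(a)}\Pi$. The sequence
$$0\to e_i\Pi\xrightarrow{\mu}\Pi_\oplus\xrightarrow{\pi}e_i\Pi_+\to0$$
is exact. Choose a homogeneous basis $\mathcal Y$ of a complement to the image of $\mu$. Then $e_i\Pi\oplus\Pi_\oplus$ has the basis consisting of $e_i$, $\mu e_i$, and the elements $y,\pi y,\mu\pi y$ for $y\in\mathcal Y$.

We have $\overline U=(e_i\Pi\oplus\Pi_\oplus)^{\ot m}\ot(e_k\Pi)^{\ot(n-m)}\ot\Z[S_n]$. Consider the tensors
$$y_1\ot\cdots\ot y_m\ot y'\ot\tau,\qquad y_p\in\{e_i\}\cup\mathcal Y.$$
Here $y'$ runs over a homogeneous basis of $(e_k\Pi)^{\ot(n-m)}$ containing $e_k^{\ot(n-m)}$, and $\tau$ runs over representatives of $S_m\backslash S_n$ containing $1$. Lift each tensor to a homogeneous $u\in U_{D(u)}$, where $D(u)=\{p\mid y_p\in\mathcal Y\}$. We may take $e_\jj$ to be one of these lifts.

Write $\mu_X$ and $\pi_Y$ for products over subsets $X,Y\subset[1,m]$. Consider all the elements $\mu_X\pi_Y\sigma u$, with $\sigma\in S_m$, for which the composition is defined. They reduce to a basis of $\overline U$. By Lemma \ref{pbw}, they form a basis of $U$ over $K$, and hence over any $\k$.

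By (\ref{pimu}), the span of those with a fixed $u$ is stable under all the $\pi_p$. For $u=e_\jj$, this span meets $U_\emptyset$ in $\k[S_m]e_\jj$, and meets $U_{\{p\}}$ in $\mu_p\k[S_m]e_\jj$. Its contribution to the cokernel is therefore the quotient of $\k[S_m]$ by the sum of the right ideals $(\la_i+\nu\sum_{q\neq p}s_{pq})\k[S_m]$. This quotient is $\mathsf C_m$. \qed

\section{\bf Properties of the derived reflection functors}

Until \ref{dynkin}, the quiver $Q$ is connected and not a finite Dynkin quiver. The ring $\k$ and the parameters are arbitrary. We write $\DD(\A)$ for the derived category of left $\A$-modules.

\subsection{}
We first prove Gan's conjecture and the derived equivalence.

\begin{theorem}\label{main}
{\rm (i)} There are natural isomorphisms $R^rF_i(V)\cong H^r(\CC^\bullet(V))$ of $\B\rtimes S_n$-modules, for all $r$ and $V$.

{\rm (ii)} The functor $\mathbf RF_i:\DD(\A_{n,\la,\nu})\to\DD(\A_{n,r_i\la,\nu})$ is an equivalence. It restricts to an equivalence of the bounded derived categories.
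\end{theorem}

\begin{proof}
Over $K$, Lemmas \ref{pbw} and \ref{origin}(i) allow us to apply Lemma \ref{nak} to $P_\bullet$. So $T_i$ is good, and $P_\bullet\to T_i$ is a $K$-linear homotopy equivalence. It is therefore a projective resolution over every $\k$. This proves (i).

Next, consider the map $\A'\to\Hom_\A(P_\bullet,T_i)$ over $K$ given by the right action. Its cone is a bounded complex of good modules, with acyclic reductions by Lemma \ref{origin}(i). By Lemma \ref{nak}, the cone is contractible. Hence $\A'\cong\RHom_\A(T_i,T_i)$ over every $\k$.

Let $\Sigma\subset I^n$ be closed under $\jj\mapsto t(\jj,\xi)$. By (\ref{shape}), the resolution $P_\bullet e_\jj$ of $T_ie_\jj$ has one term $\A e_\jj$. Its other terms are sums of modules $\A e_{t(\jj,\xi)}$ with smaller $|\Delta|$. By induction on $|\Delta(\jj)|$,
\begin{equation}\label{thick}
\parbox{0.8\textwidth}{$\{T_ie_\jj\}_{\jj\in\Sigma}$ and $\{\A e_\jj\}_{\jj\in\Sigma}$ generate the same thick subcategory of $\DD(\A)$.}
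\end{equation}
Taking $\Sigma=I^n$, we see that $T_i$ is a compact generator. So $\RHom_\A(T_i,-)$ is an equivalence by derived Morita theory \cite{R1,R2}. Moreover, by (\ref{thick}), a complex $X$ has bounded cohomology if and only if $\RHom_\A(T_i,X)$ does.
\end{proof}

\subsection{}
Let $\M_m$ be the Serre subcategory of $\A$-modules $V$ such that $V_\jj=0$ whenever $|\Delta(\jj)|<m$. Thus $\M_0$ contains all modules, and $\M_{n+1}=0$. Let $\DD_m$ be the category of bounded complexes with cohomology in $\M_m$. Define $\M'_m$ and $\DD'_m$ likewise for $\A'$. Part (i) below says that $\mathbf RF_i$ is perverse in the sense of Chuang and Rouquier \cite{CR}.

\begin{theorem}\label{perverse}
Let $0\leq m\leq n$.

{\rm (i)} $\mathbf RF_i$ restricts to an equivalence $\DD_m\to\DD'_m$. For $V\in\M_m$, the module $R^rF_i(V)$ vanishes if $r<m$, and lies in $\M'_r$ if $r\geq m$. The functor $R^mF_i$ induces an equivalence $\M_m/\M_{m+1}\to\M'_m/\M'_{m+1}$.

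{\rm (ii)} $\M_m\neq\M_{m+1}$ if and only if $\mathsf C_m\neq0$.

{\rm (iii)} The largest $r$ with $R^rF_i\neq0$ equals the largest $m\leq n$ with $\mathsf C_m\neq0$.
\end{theorem}

\begin{proof}
(i) The first assertion is (\ref{thick}) for $\Sigma=\{\jj\mid|\Delta(\jj)|<m\}$. The second follows from (\ref{shape}) and Theorem \ref{main}(i). The quotient $\DD_m/\DD_{m+1}$ has a bounded t-structure with heart $\M_m/\M_{m+1}$. The equivalence induced by $\mathbf RF_i[m]$ sends this heart into the corresponding heart for $\A'$. So it is t-exact, and restricts to an equivalence of the hearts.

(ii) Let $V\in\M_m$ have $V_\jj\neq0$, where $|\Delta(\jj)|=m$. Each $\mu_p$ vanishes on $V_\jj$. By (\ref{pimu}), $V_\jj$ is a $\mathsf C_m$-module, so $\mathsf C_m\neq0$. Conversely, suppose $\mathsf C_m\neq0$. By Lemma \ref{top}, $R^mF_i(\A)$ lies in $\M'_m$ but not in $\M'_{m+1}$. Now use (i).

(iii) We have just seen that $\mathsf C_m\neq0$ implies $R^mF_i\neq0$. If $\mathsf C_m=0$ for all $m$ with $r\leq m\leq n$, then $\M'_r=0$ by (i) and (ii). Since $R^rF_i$ takes values in $\M'_r$, it vanishes.
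\end{proof}

For example, let $\k=\C$ and $\nu\neq0$. By \cite[Lemma 5.11]{Ga}, the simple $\mathsf C_m$-modules for $m\geq1$ correspond to rectangular Young diagrams of height $a$ and width $b$, with $ab=m$ and $\la_i=(a-b)\nu$. So if $\la_i=\pm p\nu$ with $p\in\Z_{\geq0}$, the cohomological dimension of $F_i$ is
$$\max\{a(a+p)\mid a\in\Z_{\geq0},\ a(a+p)\leq n\}.$$

The hypothesis of \cite[Theorem 5.1]{Ga} is $(\la,\nu)\in\Lambda_i$. This means that $\la_i\pm\nu(s_{12}+\cdots+s_{1m})$ are invertible in $\k[S_m]$ for $1\leq m\leq n$.

\begin{corollary}\label{sharp}
The following are equivalent: {\rm (a)} $F_i$ is an equivalence; {\rm (b)} $F_i$ is exact; {\rm (c)} $\la_i+p\nu$ is invertible in $\k$ for all integers $|p|<n$; {\rm (d)} $(\la,\nu)\in\Lambda_i$.
\end{corollary}

\begin{proof}
Clearly (a) implies (b). If (b) holds, then $\mathsf C_m=0$ for $1\leq m\leq n$. The trivial or the sign character maps $\mathsf C_{|p|+1}$ onto $\k/(\la_i+p\nu)$, so (c) holds. The Jucys--Murphy element $X=s_{12}+\cdots+s_{1m}$ satisfies $\prod_{|p|<m}(X-p)=0$ in $\Z[S_m]$. So $\prod_{|p|<m}(\la_i+p\nu)$ is a multiple of $\la_i\pm\nu X$ in $\k[X]$, and (c) implies (d). Finally, (d) gives $\M_1=\M'_1=0$, and then (a) follows from Theorem \ref{perverse}(i).
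\end{proof}

\subsection{}
In compositions of reflection functors, each factor is taken at the parameter produced by the preceding ones.

\begin{theorem}\label{braid}
Let $w=s_{i_1}\cdots s_{i_k}$ be reduced. Then $T_{i_1}\lot\cdots\lot T_{i_k}$ has cohomology only in degree $0$, and up to isomorphism this bimodule depends only on $w$. Hence both the $F_i$ and the $\mathbf RF_i$ satisfy the braid relations: $F_iF_j\cong F_jF_i$ if no edge joins $i$ and $j$, and $F_iF_jF_i\cong F_jF_iF_j$ if exactly one does.
\end{theorem}

\begin{proof}
The algebras and the bimodules $T_i$ are free over $K$, so derived tensor products commute with derived base change. We work over $K$. Let $T$ be the derived tensor product. As a complex of graded left modules, it is quasi-isomorphic to a bounded complex $P$ of finitely generated projectives.

By Lemmas \ref{origin}(ii) and \ref{nak}, $T$ is a good module in degree $0$, and this persists after any base change. The multiplication map $\overline T=J_{i_1}\ot\cdots\ot J_{i_k}\to\overline\A$ is injective after tensoring with any field. So it identifies $\overline T$ with a saturated subgroup of $\overline\A$. Such a subgroup is determined by its rational span, which depends only on $w$. Thus, if $T'$ comes from a second reduced expression, there is a graded bimodule isomorphism $\overline\varphi:\overline T\to\overline{T'}$.

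By Theorem \ref{main}(ii), the cohomology of $\Hom_\A(P,T')_{\mathbb F}$ is $\A_{\mathbb F}$, placed in degree $0$. By Lemma \ref{nak}, $\Hom_\A(T,T')$ is good, has reduction $\Hom_{\overline\A}(\overline T,\overline{T'})$, and lives in weights $\geq0$. Since the variables of $K$ have weight $2$, the reduction map is bijective in weights $0$ and $1$.

So $\overline\varphi$ lifts to a map $\varphi$ of left modules of weight $0$, which is bijective by Nakayama's lemma. The algebra acting on the right is generated over $K$ by elements $x$ of weight $0$ and $1$. For each of them, the map $v\mapsto\varphi(vx)-\varphi(v)x$ has weight $0$ or $1$ and reduces to zero. It therefore vanishes, and $\varphi$ is a bimodule isomorphism.

The last assertion follows since $T$ represents both $F_{i_k}\cdots F_{i_1}$ and $\mathbf RF_{i_k}\cdots\mathbf RF_{i_1}$.
\end{proof}

\subsection{}\label{dynkin}
Now let $Q$ be any finite quiver. Embed it as a full subquiver of a connected non-Dynkin quiver $\widehat Q$, and extend $\la$ by zero. Modules for $Q$ are the same as modules $V$ for $\widehat Q$ with $V_\jj=0$ for all $\jj\notin I^n$. This identification respects $\CC^\bullet$ and $F_i$ for $i\in I$.

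\begin{corollary}\label{anyQ}
For any finite quiver $Q$, we have the following.

{\rm (i)} The functors $F_i$ satisfy the braid relations for all parameters.

{\rm (ii)} If $(\la,\nu)\in\Lambda_i$, then $H^r(\CC^\bullet(V))=0$ for all $V$ and all $r>0$.

{\rm (iii)} The equivalence $\mathbf RF_i$ for $\widehat Q$ restricts to an equivalence between the categories of complexes whose cohomology is supported on $Q$.
\end{corollary}

\begin{proof}
Parts (i) and (ii) follow by restriction from $\widehat Q$. For (iii), apply (\ref{thick}) to the complement of $I^n$.
\end{proof}

Gan proved (ii) for $\nu=0$ in \cite[Proposition 5.9]{Ga}, and left the case $\nu\neq0$ open.

Theorem \ref{main}(i) itself fails for every Dynkin quiver, every $i$ and every $n$. Take $\k$ to be a field, $\la=0$ and $\nu=0$. The preprojective algebra is then finite dimensional and self-injective, and hence so is $\A$. Thus $R^nF_i(\A)=0$. But $H^n(\CC^\bullet(\A))_{(i,\ldots,i)}\neq0$, because the images of the $\pi_p$ have positive weight.

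\section{\bf Symplectic reflection algebras for wreath products}

\subsection{}
From now on, algebras and equivalences are $\C$-linear. Let $(\V,\omega)$ be a symplectic space of dimension $2d$, and $G\subset Sp(\V)$ a finite group. For $g\in G$, let $\pr_g$ be the projection onto $\V^g$ along the image of $1-g$, and put
$$\ag(g)=\tfrac12\operatorname{codim}\V^g,\qquad\omega_g(v,w)=\omega((1-\pr_g)v,w).$$
We call $g$ \emph{elliptic} if $\ag(g)=d$. Let $S$ be the set of elements with $\ag(g)=1$, and $\p$ the space of conjugation invariant functions on $S$. For $x\in\p$, the symplectic reflection algebra $\hh_x$ is the quotient of $T\V\rtimes G$ by
$$[v,w]=\omega(v,w)+\sum_{s\in S}x_s\omega_s(v,w)s\qquad(v,w\in\V).$$
Its associated graded algebra is $\operatorname{Sym}(\V)\rtimes G$, by \cite[Theorem 1.3]{EG}. We consider two cases, always with $n\geq2$.

\medskip
{\bf Case (I)}: $G=S_n\ltimes\Gamma^n$ and $\V=(\C^2)^{\oplus n}$, where $\{1\}\neq\Gamma\subset SL_2(\C)$. We write $x=(k,c)$, where $k$ is the value on the elements $s_{\ell m}\gamma_\ell\gamma_m^{-1}$, and $c_\gamma$ is the value on $\gamma_\ell$ for $\gamma\neq1$. Let $Q$ be the McKay quiver, and $N_j$ the irreducible $\Gamma$-module at the vertex $j$, with $N_0$ trivial. By \cite[Theorem 3.5.2]{GG} and rescaling, $\hh_x$ is Morita equivalent to $\A_{n,\la,\nu}$, where
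$$\la_j=\frac1{|\Gamma|}\operatorname{tr}\Big(1+\sum_{\gamma\neq1}c_\gamma\gamma\ \Big|\ N_j\Big),\qquad\nu=\frac k2.$$
This identifies $\p$ with the space of all $(\la,\nu)$ with $\la\cdot\delta=1$. Let $\widetilde W$ be the group generated by $W$ and the automorphisms of the graph $Q$.

\medskip
{\bf Case (II)}: $G=S_n$ and $\V=\mathfrak h\oplus\mathfrak h^*$, where $\mathfrak h$ is the reflection representation. Here $x$ is a number $k$, and $\hh_k$ is the rational Cherednik algebra of type A. Up to sign, the parameter of \cite{BEG} is $k/2$.

\begin{theorem}\label{class}
In Case {\rm (I)}, let $\la\cdot\delta=\la'\cdot\delta=1$, and suppose $(n,|\Gamma|)\neq(2,2)$. Then $\A_{n,\la,\nu}$ and $\A_{n,\la',\nu'}$ are derived equivalent if and only if
\begin{equation}\label{cond}
\la'\in\widetilde W\la\qquad\mbox{and}\qquad\nu'\in\pm\nu+\Z.
\end{equation}
If $(n,|\Gamma|)=(2,2)$, they are derived equivalent if and only if {\rm (\ref{cond})} holds either as written, or after replacing $(\la_0,\nu)$ by $(\nu+\frac12,\la_0-\frac12)$.
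\end{theorem}

\begin{theorem}\label{typeA}
In Case {\rm (II)}, $\hh_k$ and $\hh_{k'}$ are derived equivalent if and only if $k'\in\pm k+2\Z$.
\end{theorem}

Yekutieli and Zhang \cite{YZ} proved that an algebra derived equivalent to a simple Goldie algebra is Morita equivalent to it. Since $\hh_x$ is noetherian, we obtain the following.

\begin{corollary}
The conditions in Theorems \ref{class} and \ref{typeA} are necessary for Morita equivalence. They are sufficient if one of the two algebras is simple.
\end{corollary}

By \cite{L1}, $\hh_x$ is simple outside a countable union of proper subvarieties of $\p$.

\subsection{}\label{suff}
We first check that the conditions are sufficient. The reflections $r_i$ are realized by Theorem \ref{main}. Graph automorphisms induce isomorphisms of algebras. Twisting by the sign character of $S_n$ changes the sign of $k$.

By \cite[Theorem 1.2]{L2}, parameters with integral difference give derived equivalent algebras. The lattice of such differences is the direct sum of the coweight lattices of the Kleinian slices \cite[\S2.2]{L2}. The slice $\langle s_{12}\rangle$ contributes the shifts of $k/2$ by integers.

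Finally, if $(n,|\Gamma|)=(2,2)$, then $G$ is the Weyl group $B_2$. Rotation through $\pi/4$ normalizes it and exchanges $k$ and $c$. This is the extra substitution in Theorem \ref{class}.

\subsection{}
Let $M$ be the space of class functions on $G$, and $M_\Z$ the lattice of virtual characters. Let $M_r$ consist of the functions supported where $\ag(g)=r$. For $s\in S$, $x\in\p$ and $f\in M$, put
$$b(s,g)=\tfrac12\operatorname{tr}\big(\pr_g(1-\pr_s)\big),\qquad(D_xf)(g)=\sum_{s\in S}x_s\,b(s,g)f(sg).$$
We also use the forms $\vol_g=\omega_g^{\ag(g)}/\ag(g)!$, as in \cite[\S2]{EG}.

\begin{lemma}\label{bsg}
{\rm (i)} If $\V^g\subset\V^s$, then $b(s,g)=0$ and $\ag(sg)\leq\ag(g)$. Otherwise $b(s,g)>0$, $\V^{sg}=\V^s\cap\V^g$ and $\ag(sg)=\ag(g)+1$.

{\rm (ii)} The operators $D_x$ commute with each other, and map $M_{r+1}$ to $M_r$.
\end{lemma}

\begin{proof}
(i) We may assume that $G$ acts on $\V$ by quaternionic linear isometries. Then $2b(s,g)$ is the trace of a product of two orthogonal projections. It is nonnegative, and vanishes exactly when $\V^g\subset\V^s$; in that case $\V^g\subset\V^{sg}$. Otherwise the quaternionic line $\operatorname{Im}(1-s)$ is not contained in $\operatorname{Im}(1-g)$, and so meets it trivially. If $sgv=v$, then $gv-v=s^{-1}v-v$ lies in both images. Hence $\V^{sg}=\V^s\cap\V^g$, which has quaternionic codimension $1$ in $\V^g$.

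(ii) We claim that $\omega_s\wedge\vol_g=b(s,g)\vol_{sg}$. The left side depends only on the restriction of $\omega_s$ to $\V^g$. If this restriction is nonzero, it has kernel $\V^{sg}$. So it is a multiple of $\omega$ on the complementary plane, and taking traces shows that the multiple is $b(s,g)$. This proves the claim.

Now $(D_xD_yf)(g)=\sum x_sy_{s'}\,b(s,g)b(s',sg)f(s'sg)$, and
$$b(s,g)b(s',sg)\vol_{s'sg}=\omega_{s'}\wedge\omega_s\wedge\vol_g.$$
The substitution $(s',s)\mapsto(s'ss'^{-1},s')$ preserves $s's$. It also preserves $\omega_{s'}\wedge\omega_s$, since $s'$ fixes every multiple of $\omega_{s'}$ in $\Lambda\V^*$. It interchanges the roles of $x$ and $y$.
\end{proof}

For $m\in M_d$, we have $(D_x^dm)(1)=\sum_{g\text{ elliptic}}A_x(g)m(g)$, where
\begin{equation}\label{Ax}
A_x(g)=\sum_{s_d\cdots s_1=g}\ \prod_{r=1}^dx_{s_r}\,b(s_r,s_{r-1}\cdots s_1).
\end{equation}
Here $s_1,\ldots,s_d\in S$. By Lemma \ref{bsg}(i), all the factors $b$ in this sum are positive. Define
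$$\|x\|^2=\sum_{g\text{ elliptic}}\frac{|A_x(g)|^2}{\det(1-g)}.$$
The denominators are positive, because the eigenvalues of $g$ come in complex conjugate pairs.

\begin{lemma}\label{nondeg}
In Cases {\rm (I)} and {\rm (II)}, $x\neq0$ implies $\|x\|>0$. Equivalently, $D_x^d$ is nonzero on $M_d$.
\end{lemma}

\begin{proof}
In Case (II), take $g$ to be an $n$-cycle. In Case (I), there are three possibilities.

If $k=0$ and $c_\gamma\neq0$, then $A_x(\gamma_1\cdots\gamma_n)=n!\,c_\gamma^n$.

If $c=0$, take $g=(s_{12}\gamma_1\gamma_2^{-1})s_{12}s_{23}\cdots s_{n-1,n}$ with $\gamma\neq1$. It is elliptic, and $A_x(g)$ is a positive multiple of $k^n$.

If $kc_\gamma\neq0$, take $g=(1\,2\cdots n)\gamma_1$. By parity, a factorization in (\ref{Ax}) has exactly $n-1$ factors lying over transpositions, and these form a tree on $[1,n]$. After conjugating by $\Gamma^n$, we may assume that they lie in $S_n$. The remaining factor is then some $\gamma'_\ell$, with $\gamma'$ conjugate to $\gamma$. So $A_x(g)$ is a positive multiple of $k^{n-1}c_\gamma$.
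\end{proof}

Identify $M_0\oplus M_1$ with the space of affine functions on $\p$, by
$$l_f(x)=\frac1{|G|}\Big(f(1)+\sum_{s\in S}x_sf(s)\Big).$$
Let $\LL$ be the lattice of functions $l_f$ with $f\in(M_0\oplus M_1)\cap M_\Z$. Let $\mathscr G$ be the group of affine automorphisms of $\p$ which preserve $\LL$ and whose linear parts preserve $\|\cdot\|$.

\begin{proposition}\label{rigid}
In Cases {\rm (I)} and {\rm (II)}, if $\hh_z$ and $\hh_{z'}$ are derived equivalent, then $z'\in\mathscr Gz$.
\end{proposition}

We postpone the proof to Section 6.

\subsection{}
We now deduce the necessity in Theorems \ref{class} and \ref{typeA}.

In Case (I), the space $M_0\oplus M_1$ has a basis consisting of the regular character, the characters $\Ind_\Gamma^GN_j$ for $j\neq0$, and $\Ind_{S_2}^G\mathrm{sgn}$. This is a basis of its intersection with $M_\Z$. Indeed, in a linear combination the multiplicity of the trivial character is the coefficient of the regular character. The multiplicity of the sign character then determines the last coefficient over $\Z$. The multiplicities of the $G$-modules $N_j^{\oplus n}$ determine the others over $\Z$.

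By Frobenius reciprocity, the corresponding functions $l_f$ are $1$, $\la_j$ and $\frac12-\nu$. Hence
$$\LL=\Z^I\oplus\Z(\tfrac12-\nu),$$
where $\alpha\in\Z^I$ stands for the function $\la\cdot\alpha$, so that $\delta$ is the constant $1$.

In Case (II), the same argument gives $\LL=\Z\oplus\Z\frac{1-k}2$. An affine map preserving this lattice sends $k$ into $\pm k+2\Z$. This proves Theorem \ref{typeA}.

Return to Case (I), and let $\mathscr G_0$ be the group of linear parts of elements of $\mathscr G$. It acts faithfully on
\begin{equation}\label{sum}
\LL/\Z=(\Z^I/\Z\delta)\oplus\Z\nu,
\end{equation}
where the first summand is the finite root lattice. The function $\|\cdot\|$ is continuous, homogeneous and positive away from $0$. So $\mathscr G_0$ is bounded, and hence finite.

The group $\mathscr G$ contains each $r_i$, and the map $\nu\mapsto-\nu$. To see this, choose $z$ at which a basis of $\LL$ takes rationally independent values. An affine map preserving $\LL$ is determined by its value at $z$. Now apply \ref{suff} and Proposition \ref{rigid}.

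Choose a $\mathscr G_0$-invariant positive definite form on (\ref{sum}). By the preceding paragraph, the two summands are orthogonal, and on the first the form is a multiple of the Cartan form. Both summands are orthogonally indecomposable. A positive definite lattice has a unique decomposition into such summands \cite{Kn}. So an element of $\mathscr G_0$ preserves both summands or exchanges them. The latter is possible only if $|\Gamma|=2$.

Suppose $|\Gamma|=2$ and $n\geq3$. An exchange would give $\|(1,0)\|=\|(0,1)\|$ in the coordinates $(k,c)$. For $x=(0,1)$, only $g=-1$ contributes, and $\|x\|^2=n!^2/4^n$. For $x=(1,0)$, let $g$ be a Coxeter element of $D_n\subset G$. Then $\det(1-g)=16$ on $\V$. By the formula $n!h^n/|W|$, with $h$ the Coxeter number (see \cite{CS}), $g$ has $2(n-1)^n$ factorizations into $n$ reflections of $D_n$.

For each factorization, the product of the factors $b$ in (\ref{Ax}) is the Gram determinant of the corresponding unit root vectors. Indeed, each factor is the squared distance from one of these vectors to the span of the preceding ones. The lattice $D_n$ has discriminant $4$, so this determinant is at least $4/2^n$. Hence
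$$\|(1,0)\|^2\geq\big(2(n-1)^n\big)^2/4^n>n!^2/4^n,$$
and there is no exchange. For $n=2$, an exchange can be removed by the extra symmetry in \ref{suff}.

It remains to consider $\phi\in\mathscr G$ preserving both summands. It sends $\nu$ into $\pm\nu+\Z$, and induces an isometry of $\Z^I$ fixing $\delta$. This isometry permutes the real roots, and hence the alcoves of the real affine space $\la\cdot\delta=1$. After composing with an element of $W$, it preserves the fundamental alcove, and so permutes the $\epsilon_j$. Thus $\phi$ acts on $\la$ by an element of $\widetilde W$. This proves Theorem \ref{class}.

\section{\bf Proof of Proposition \ref{rigid}}

\subsection{}
Let $\RR$ be a commutative $\C$-algebra, $x\in\p\ot\RR$, and $\hh=\hh_x$ the corresponding $\RR$-algebra. Over $\C$, the following lemma is due to \cite{AFLS} for $x=0$, and to \cite[Theorem 1.8]{EG} for very general $x$. The number of traces was found for all $x$ by Konstein and Tyutin \cite{KT}. We need all parameters, in families.

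\begin{lemma}\label{HH}
The Hochschild cohomology $HH^r(\hh)$ over $\RR$ is free. Its rank is the number of conjugacy classes with $2\ag(g)=r$. The elliptic classes give a basis of $\hh/[\hh,\hh]$.
\end{lemma}

\begin{proof}
The bimodule $\hh$ has a Koszul resolution with terms
\begin{equation}\label{bires}
\hh\ot_{\RR G}(\Lambda^r\V\ot\RR G)\ot_{\RR G}\hh;
\end{equation}
see \cite[\S2]{EG}. So $HH^\bullet(\hh)$ is the cohomology of $C^\bullet=(\Lambda^\bullet\V^*\ot\hh)^G$, with differential
$$\xi\ot h\mapsto\sum_\alpha v^\alpha\wedge\xi\ot[v_\alpha,h].$$
Here $v_\alpha$ and $v^\alpha$ are dual bases. Filter this complex by $F_pC^r=(\Lambda^r\V^*\ot\hh_{\leq p+r})^G$. The filtration is exhaustive and bounded below.

Before taking invariants, the associated graded complex is a direct sum over $g\in G$. The summand for $g$ is the Koszul complex of the linear forms $v_\alpha-gv_\alpha$. Its cohomology is
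$$\Omega_g=\vol_g\wedge\Lambda(\V^g)^*\ot\operatorname{Sym}(\V^g)\,g\ot\RR.$$
Lift $\vol_g\wedge\xi\ot\varphi g$ to $\Lambda\V^*\ot\hh$ by replacing the homogeneous polynomial $\varphi$ with its symmetrization $\widetilde\varphi$. This lifting is $G$-equivariant.

Use a basis adapted to $\V=\V^g\oplus\operatorname{Im}(1-g)$. Only the $v_\alpha\in\V^g$ contribute to the differential of the lift, since $\vol_g$ kills the other $v^\alpha$. For $v\in\V^g$, the defining relations give
$$[v,\widetilde\varphi g]\equiv\{v,\varphi\}g+\sum_{s:\ \V^g\not\subset\V^s}\psi_s\,sg$$
modulo terms of degree less than $\deg\varphi-1$, for some polynomials $\psi_s$. By Lemma \ref{bsg}(i), each $sg$ here has $\ag(sg)>\ag(g)$.

Thus the next differential in the spectral sequence, which lowers $p$ by $2$, is triangular for the filtration of $(\bigoplus_g\Omega_g)^G$ by $\ag(g)$. Its diagonal part is the de Rham differential of $\V^g$, once $\omega$ is used to identify $\V^g$ with its dual. By the Poincar\'e lemma, the diagonal part has cohomology freely spanned by the class sums of the elements $\vol_g\ot g$. These lie in the even degrees $2\ag(g)$, so all further differentials vanish. This proves the first assertion.

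In the top degree, the elliptic class sums are cocycles, and so form a basis of $HH^{2d}(\hh)=\hh^G/[\V,\hh]^G\cong\hh/[\hh,\hh]$.
\end{proof}

\begin{lemma}\label{traces}
The restrictions to $G$ of the $\RR$-linear traces $\hh_x\to\RR$ form the module $U_x=e^{-D_x}(M_d\ot\RR)$.
\end{lemma}

\begin{proof}
Let $\theta$ be a trace, and $\theta_r$ the component of $\theta|_G$ in $M_r\ot\RR$. For $v,w\in\V^g$, we have $\theta([v,w]g)=\theta([v,wg])=0$. Summing over the pairs in a symplectic basis of $\V^g$ gives
$$(d-r)\theta_r=-D_x\theta_{r+1}\qquad(r<d).$$
Hence $\theta|_G=e^{-D_x}\theta_d$. By Lemma \ref{HH}, $\theta_d$ can be prescribed arbitrarily.
\end{proof}

By Lemma \ref{nondeg}, the linear map $y\mapsto D_y|_{M_d}$ is injective. So $U_x$ determines $x$.

\subsection{}
Let $z\in\p$. By Quillen's theorem on filtered rings \cite[\S6]{Qu}, we have $K_0(\hh_z)=K_0(\C G)$, and similarly for $\hh_z\ot\hh_z^{\mathrm{op}}$. A class function $f$ defines the functional $[\hh_z\varepsilon]\mapsto f(\varepsilon)$, for idempotents $\varepsilon\in\C G$. This identifies $M_\Z$ with the dual of $K_0(\hh_z)$.

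Now let $\RR$ be a finite dimensional local $\C$-algebra, and let $x\in\p\ot\RR$ lift $z$. Then $K_0(\hh_x)=K_0(\hh_z)$. The module $U_x$ consists of the functionals on $K_0$ induced by traces.

\begin{lemma}\label{versal}
Every flat deformation of $\hh_z$ over $\RR$ is isomorphic, as a deformation, to $\hh_x$ for some $x\in\p\ot\RR$ lifting $z$.
\end{lemma}

\begin{proof}
Suppose that $\hh_{z+\epsilon y}$ is a trivial deformation over $\C[\epsilon]/(\epsilon^2)$. A trivialization induces the identity on $K_0$. So $U_{z+\epsilon y}=U_z[\epsilon]$, and $y=0$. Thus the Kodaira--Spencer map $\p\to HH^2(\hh_z)$ is injective. It is bijective by Lemma \ref{HH}.

Now use induction along small extensions of $\RR$, with kernel $\mathfrak j$. Two lifts of a given deformation differ by a class in $HH^2(\hh_z)\ot\mathfrak j$. We can remove this class by adding an element of $\p\ot\mathfrak j$ to $x$.
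\end{proof}

\subsection{}
Suppose that $\hh_z$ and $\hh_{z'}$ are derived equivalent. By \cite{R1,R2}, there is a two-sided tilting complex $X$ of $\hh_z$-$\hh_{z'}$-bimodules. Let $u\in GL(M_\Z)$ be the transpose of the induced isomorphism $K_0(\hh_{z'})\to K_0(\hh_z)$.

\medskip
{\bf Step 1}, \emph{$u$ is an isometry}:
Identify the $K_0$ groups of left and right modules by duality. The equivalence $X\lot-\lot X^{-1}$ of bimodule categories sends $\hh_{z'}$ to $\hh_z$. It sends $\hh_{z'}\varepsilon'\ot\varepsilon\hh_{z'}$ to $X\varepsilon'\ot\RHom_{\hh_z}(X\varepsilon,\hh_z)$. So $u$ preserves the class of the diagonal bimodule, regarded as a bilinear form on $M_\Z$. By (\ref{bires}), the Hermitian extension of this form is
$$\langle f,f'\rangle=\frac1{|G|}\sum_{g\in G}\det(1-g)\overline{f(g)}f'(g).$$
It is positive definite on $M_d$, and has radical $\bigoplus_{r<d}M_r$. Hence $u$ preserves this radical, and induces a unitary map $\bar u$ on the quotient $M_d$.

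\medskip
{\bf Step 2}, \emph{deforming the equivalence}:
Let $\mathfrak m_z\subset\C[\p]$ be the maximal ideal of $z$. Put $\RR=\C[\p]/\mathfrak m_z^N$, and let $x\in\p\ot\RR$ be the tautological point. Represent $X$, as a complex of left modules, by a bounded complex $Y$ of finitely generated projectives.

We lift $Y$ to a complex $Y_\RR$ of projective $\hh_x$-modules, as in \cite{R3}. The terms lift because idempotents lift. At each small extension, the obstruction to lifting the differential lies in a sum of copies of $\Hom(Y,Y[2])$, which is zero.

The complex $\Hom^\bullet(Y_\RR,Y_\RR)$ is a bounded complex of free $\RR$-modules, and its reduction has cohomology only in degree $0$. As in Lemma \ref{nak}, it is homotopy equivalent to a free module in degree $0$. So the opposite of the algebra of homotopy classes of endomorphisms of $Y_\RR$ is a flat deformation of $\hh_{z'}$. By Lemma \ref{versal}, it is $\hh_{x'}$ for some $x'\in\p\ot\RR$ lifting $z'$.

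Given a trace $\theta$ on $\hh_x$, apply it to the alternating sum of the Hattori--Stallings traces of an endomorphism of $Y_\RR$. This gives a trace $\theta'$ on $\hh_{x'}$. Its value on an idempotent $\varepsilon\in\C G$ is the value of $\theta$ on the class of the corresponding summand of $Y_\RR$. That class is $[X\varepsilon]$. Thus $uU_x\subset U_{x'}$. By Step 1 and Lemma \ref{traces},
$$ue^{-D_x}m=e^{-D_{x'}}\bar um\qquad(m\in M_d).$$

Take components in $M_{d-1}$, and apply a fixed linear left inverse of $y\mapsto D_y|_{M_d}$. This gives $x'=\phi(x)$, for a polynomial map $\phi:\p\to\p$ which does not depend on $N$. We have $\phi(z)=z'$. Since $N$ is arbitrary, we obtain the polynomial identity
\begin{equation}\label{key}
ue^{-D_x}m=e^{-D_{\phi(x)}}\bar um\qquad(x\in\p,\ m\in M_d).
\end{equation}

\medskip
{\bf Step 3}, \emph{$\phi$ is affine}:
The map $\phi$ is injective, since $U_x$ determines $x$. Let $e\geq1$ be its degree. Evaluate (\ref{key}) at $1\in G$. The left side has degree at most $d$ in $x$. The right side is $(-1)^d(D^d_{\phi(x)}\bar um)(1)/d!$. By Lemma \ref{nondeg}, it has degree $de$ for a suitable $m$. So $e=1$, and $\phi$ is an affine automorphism. Let $\phi_0$ be its linear part.

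\medskip
{\bf Step 4}, \emph{$\phi\in\mathscr G$}:
Differentiate (\ref{key}) $r$ times in a direction $y\in\p$. By Lemma \ref{bsg}(ii), we get
\begin{equation}\label{diff}
ue^{-D_x}D_y^rm=e^{-D_{\phi(x)}}D^r_{\phi_0y}\bar um.
\end{equation}
For $r=d$, this reads $uD_y^dm=D^d_{\phi_0y}\bar um$. So $u$ preserves $M_0$. The lattice $M_0\cap M_\Z$ is spanned by the regular character, so $u$ acts on $M_0$ by a sign $\kappa$. Now $|G|^{1/2}\|y\|$ is the norm of the functional $m\mapsto(D_y^dm)(1)$ on $M_d$, and $\bar u$ is unitary. Hence $\|\phi_0y\|=\|y\|$.

The elements $D_y^{d-1}m$ span $M_1$. Indeed, every nonzero functional on $M_1$ has the form $f\mapsto(D_yf)(1)$ with $y\neq0$, and this does not kill $D_y^{d-1}M_d$ by Lemma \ref{nondeg}. So (\ref{diff}) with $r=d-1$ gives
$$ue^{-D_x}M_1=e^{-D_{\phi(x)}}M_1.$$
In particular, $u$ preserves $M_0\oplus M_1$.

Since $b(s,1)=1$, the space $e^{-D_x}M_1$ is the kernel of the functional $f\mapsto l_f(x)$ on $M_0\oplus M_1$. Therefore the functionals $f\mapsto l_{uf}(\phi(x))$ and $f\mapsto\kappa\,l_f(x)$ have the same kernel. They agree on the regular character, so they are equal. As $u$ preserves $M_\Z$, it follows that $\phi$ preserves $\LL$. Thus $\phi\in\mathscr G$, and Proposition \ref{rigid} is proved. \qed

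\begin{thebibliography}{EGGO}

\bibitem[AFLS]{AFLS} J. Alev, M. Farinati, T. Lambre, A. Solotar,
{\it Homologie des invariants d'une alg\`ebre de Weyl sous l'action d'un groupe fini},
J. Algebra {\bf 232} (2000).

\bibitem[BEG]{BEG} Y. Berest, P. Etingof, V. Ginzburg,
{\it Morita equivalence of Cherednik algebras},
J. Reine Angew. Math. {\bf 568} (2004), {\tt math.QA/0207295}.

\bibitem[BIRS]{BIRS} A. Buan, O. Iyama, I. Reiten, J. Scott,
{\it Cluster structures for 2-Calabi--Yau categories and unipotent groups},
Compos. Math. {\bf 145} (2009).

\bibitem[CBH]{CBH} W. Crawley-Boevey, M.P. Holland,
{\it Noncommutative deformations of Kleinian singularities},
Duke Math. J. {\bf 92} (1998).

\bibitem[CBK]{CBK} W. Crawley-Boevey, Y. Kimura,
{\it On deformed preprojective algebras}, {\tt arXiv:2108.00795}.

\bibitem[CR]{CR} J. Chuang, R. Rouquier,
{\it Perverse equivalences}, preprint, 2017.

\bibitem[CS]{CS} G. Chapuy, C. Stump,
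{\it Counting factorizations of Coxeter elements into products of reflections},
J. London Math. Soc. {\bf 90} (2014).

\bibitem[EE]{EE} P. Etingof, C.-H. Eu,
{\it Koszulity and the Hilbert series of preprojective algebras},
Math. Res. Lett. {\bf 14} (2007), {\tt math/0512287}.

\bibitem[EG]{EG} P. Etingof, V. Ginzburg,
{\it Symplectic reflection algebras, Calogero-Moser space, and deformed Harish-Chandra homomorphism},
Invent. Math. {\bf 147} (2002).

\bibitem[EGGO]{EGGO} P. Etingof, W.L. Gan, V. Ginzburg, A. Oblomkov,
{\it Harish-Chandra homomorphisms and symplectic reflection algebras for wreath-products},
Publ. Math. IH\'ES {\bf 105} (2007), {\tt math/0511489}.

\bibitem[Ga]{Ga} W.L. Gan,
{\it Reflection functors and symplectic reflection algebras for wreath products},
Adv. Math. {\bf 205} (2006), {\tt math/0502035}.

\bibitem[GG]{GG} W.L. Gan, V. Ginzburg,
{\it Deformed preprojective algebras and symplectic reflection algebras for wreath products},
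J. Algebra {\bf 283} (2005).

\bibitem[GL]{GL} I. Gordon, I. Losev,
{\it On category $\mathcal O$ for cyclotomic rational Cherednik algebras},
J. Eur. Math. Soc. {\bf 16} (2014).

\bibitem[Ho]{Ho} T.J. Hodges,
{\it Morita equivalence of primitive factors of $U(\mathfrak{sl}(2))$},
Contemp. Math. {\bf 139} (1992).

\bibitem[IR]{IR} O. Iyama, I. Reiten,
{\it Fomin--Zelevinsky mutation and tilting modules over Calabi--Yau algebras},
Amer. J. Math. {\bf 130} (2008).

\bibitem[Kn]{Kn} M. Kneser,
{\it Zur Theorie der Kristallgitter}, Math. Ann. {\bf 127} (1954).

\bibitem[KT]{KT} S.E. Konstein, I.V. Tyutin,
{\it The number of independent traces and supertraces on symplectic reflection algebras},
J. Nonlinear Math. Phys. {\bf 21} (2014).

\bibitem[L1]{L1} I. Losev,
{\it Completions of symplectic reflection algebras},
Selecta Math. {\bf 18} (2012).

\bibitem[L2]{L2} I. Losev,
{\it Derived equivalences for symplectic reflection algebras},
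Int. Math. Res. Not. (2021), {\tt arXiv:1704.05144}.

\bibitem[Qu]{Qu} D. Quillen,
{\it Higher algebraic K-theory I}, Lecture Notes in Math. {\bf 341}, Springer, 1973.

\bibitem[R1]{R1} J. Rickard,
{\it Morita theory for derived categories}, J. London Math. Soc. {\bf 39} (1989).

\bibitem[R2]{R2} J. Rickard,
{\it Derived equivalences as derived functors}, J. London Math. Soc. {\bf 43} (1991).

\bibitem[R3]{R3} J. Rickard,
{\it Lifting theorems for tilting complexes}, J. Algebra {\bf 142} (1991).

\bibitem[Ti]{Ti} A. Tikaradze,
{\it Morita equivalence problem for symplectic reflection algebras}, {\tt arXiv:2404.03811}.

\bibitem[YZ]{YZ} A. Yekutieli, J.J. Zhang,
{\it Dualizing complexes and tilting complexes over simple rings},
J. Algebra {\bf 256} (2002), {\tt math/0110008}.

\end{thebibliography}
\end{document}
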